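\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\tilde}{\widetilde}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Nodal sets for H\"older metrics]{Nodal sets for H\"older continuous metrics: sharp lower bounds and the critical exponent in Nadirashvili's conjecture.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be harmonic in the unit ball of $\R^n$, $n\ge3$, with respect to a $C^\alpha$ metric, and let $u(0)=0$. For $\frac{n-3}{n-1}<\alpha\le 1$ we prove that $H^{n-1}(\{u=0\})\ge c(1+N)^\gamma$, where $N$ is the doubling index and $\gamma=1-(n-2)\frac{1-\alpha}{1+\alpha}$. The bound is linear for smooth and Lipschitz metrics, and the exponent $\gamma$ is optimal for every $\alpha$. The lower bound in Yau's conjecture follows in the same range of $\alpha$. For $\alpha<\frac{n-3}{n-1}$ Nadirashvili's conjecture is false. In dimension three it holds in every H\"older class and fails for continuous metrics that are uniformly close to the Euclidean one.
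\end{abstract}
\maketitle

\section{Introduction.}
Let $n\ge3$ and $B_r=B(0,r)\subset\R^n$. Consider real weak solutions of
\begin{equation}\label{eq:pde}
\div(A\nabla u)=0\quad\text{in }B_1,
\end{equation}
where $A$ is a symmetric matrix and
\begin{equation}\label{eq:A}
\Lambda^{-1}I\le A\le\Lambda I,\qquad |A(x)-A(y)|\le\Lambda|x-y|^\alpha .
\end{equation}
These are the harmonic functions of the metric $g$ defined by $A=\sqrt{\det g}\,g^{-1}$. Write $Z_u=\{u=0\}$ and put
$$N(u)=\log\frac{\sup_{B_{1/2}}|u|}{\sup_{B_{1/4}}|u|},\qquad \gamma=1-(n-2)\frac{1-\alpha}{1+\alpha}.$$
When $N(u)$ appears we assume that $u\not\equiv0$ in $B_{1/4}$; otherwise $Z_u$ has infinite $H^{n-1}$ measure. Note that $\gamma>0$ exactly when $\alpha>\frac{n-3}{n-1}$.

\begin{theorem}\label{Nad}
Let $\frac{n-3}{n-1}<\alpha\le1$. There are $c,C>0$, depending only on $n,\alpha,\Lambda$, such that every solution of \eqref{eq:pde} satisfies
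\begin{equation}\label{eq:main}
N(u)^\gamma\le C\big(1+H^{n-1}(Z_u\cap B_1)\big).
\end{equation}
If $u(0)=0$, then $H^{n-1}(Z_u\cap B_1)\ge c\,(1+N(u))^\gamma$.
\end{theorem}

For $\alpha=1$ the estimate is linear in $N(u)$, which is optimal because of the polynomials $\Re(x_1+ix_2)^k$. In normal coordinates it gives the linear bound for small geodesic balls of any smooth Riemannian manifold. For eigenfunctions we obtain the following.

\begin{theorem}\label{Yau}
Let $g$ be a $C^\alpha$ Riemannian metric on $\overline{B_1}$, where $\frac{n-3}{n-1}<\alpha\le1$. There are $c,\lambda_0>0$ such that every solution of $\Delta_gu+\lambda u=0$ in $B_1$ with $\lambda>\lambda_0$ satisfies
$$H^{n-1}(Z_u\cap B_1)\ge c\sqrt\lambda .$$
If $g$ is Lipschitz, then $H^{n-1}(Z_u\cap B_1)\ge c(\sqrt\lambda+N(u))$.
\end{theorem}

Thus the lower bound in Yau's conjecture holds on closed manifolds with such metrics. The next theorem shows that the exponent $\gamma$ and the threshold $\frac{n-3}{n-1}$ in Theorem \ref{Nad} cannot be improved.

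\begin{theorem}\label{Ex}
{\rm(a)} Let $0<\alpha<1$. There are $\Lambda$ and $C$, depending only on $n,\alpha$, such that for every large $\mu$ there exist a matrix $A$ satisfying \eqref{eq:A} and a solution of \eqref{eq:pde} with
$$u(0)=0,\qquad |N(u)-\mu/4|\le C,\qquad H^{n-1}(Z_u\cap B_1)\le C\mu^\gamma(\log\mu)^{2(1-\gamma)}.$$
In particular, the nodal volume has no positive lower bound if $\alpha<\frac{n-3}{n-1}$.

{\rm(b)} Let $n=3$ and $\varepsilon>0$. There exist a continuous symmetric matrix $A$ with $|A-I|\le\varepsilon$ and a solution of \eqref{eq:pde} with $u(0)=0$ and $H^2(Z_u\cap B_1)\le\varepsilon$.
\end{theorem}

Nadirashvili \cite{N} asked whether the nodal volume of a harmonic function vanishing at the center of the unit ball is bounded from below. Logunov \cite{L} proved this for smooth metrics, with the bound $\exp(c\log N/\log\log N)$ for large $N$, and deduced the lower bound in Yau's conjecture. The real-analytic case of Yau's conjecture is due to Donnelly and Fefferman \cite{DF}.

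For the Euclidean metric Logunov, Lakshmi Priya and Sartori \cite{LPS} obtained the bound $c_\varepsilon N^{1-\varepsilon}$, and remarked that their method should extend to smooth metrics. Recently Wang \cite{W} proved the linear bound in the Euclidean case. Wang's proof compares the nodal volume with a fractional moment of $\nabla\log|u|$. It uses holomorphic extension and does not treat variable coefficients. To our knowledge the linear bound is new for smooth metrics, and neither conjecture was known for $\alpha<1$.

For $\alpha<1$ unique continuation fails, as the examples of Pli\'s \cite{P} and Miller \cite{Mi} show, so the frequency is not almost monotone. We replace monotonicity by a doubling inequality that is valid below a critical frequency (Section \ref{sec:doubling}). We then regularize $\log^+|u|$ at the largest scale where the doubling index is bounded. The total variation of the resulting function controls the growth of $u$ (Sections \ref{sec:large} and \ref{sec:growth}) and is controlled by the nodal volume (Section \ref{sec:packing}). The proof does not use the nodal estimates of \cite{L,LPS,W}. Apart from standard elliptic theory, the only borrowed result is the Carleman estimate stated as Theorem \ref{Carleman}.

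Several ideas come from earlier work. The study of $u$ near its maximum in a layer of stable growth is taken from \cite{L,LPS}. Section \ref{sec:large} adapts the argument of Logunov and Malinnikova \cite{LM} for propagation of smallness. The examples use the mode switching of \cite{P,Mi}, which Filonov \cite{F} applied to construct compactly supported eigenfunctions.

Three questions are not settled here: whether Nadirashvili's conjecture holds at the endpoint $\alpha=\frac{n-3}{n-1}$ for $n\ge4$, whether the logarithm in Theorem \ref{Ex}(a) is needed, and whether the lower bound in Yau's conjecture holds for $\alpha\le\frac{n-3}{n-1}$.

\section{Doubling below a critical frequency.}\label{sec:doubling}
In Sections \ref{sec:doubling}--\ref{sec:packing} we assume that $\frac{n-3}{n-1}<\alpha\le1$ and that $u$ solves \eqref{eq:pde} in a neighborhood of $\overline{B_1}$. The letters $c,C$ denote positive constants that depend only on $n,\alpha,\Lambda$ and may change from line to line. We freely use the maximum principle, the Harnack inequality and the interior $L^2$--$L^\infty$ and Schauder estimates. Put
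$$\theta=\frac{1-\alpha}{1+\alpha},\qquad\kappa=\frac{2\alpha}{1-\alpha},\qquad\sigma=n-3+\gamma>0 .$$
If $\alpha<1$, then $\theta(1+\kappa)=1$. If $\alpha=1$, we read $r^\kappa=0$ for $r<1$, so that smallness conditions involving $r^\kappa$ are void. Define
$$M(x,r)=\log^+\sup_{B(x,r)}|u| .$$

We need the following consequence of \cite[Theorem 1]{NRT}, which is a quantitative form of an estimate of Escauriaza and Vessella \cite{EV}.

\begin{theorem}\label{Carleman}
Let $\tilde A$ be a symmetric matrix on $B_1$ with $\Lambda^{-1}I\le\tilde A\le\Lambda I$ and with Lipschitz constant at most $\Lambda'$. There are $K=K(n,\Lambda,\Lambda')\ge1$ and a function $w$ with $|x|/K\le w\le K|x|$ and $|\nabla w|\le K$ such that
$$\tau^{3/2}\|w^{-\tau}v\|_{L^2}\le K\|w^{-\tau}\div(\tilde A\nabla v)\|_{L^2}$$
for all $\tau\ge K$ and $v\in C_c^\infty(B_1\setminus\{0\})$.
\end{theorem}

\begin{lemma}\label{doubling}
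There are constants $D\ge100$ and $C$, and for every $\delta\in(0,1)$ a constant $C_\delta$, with the following property. Let $B(x,Dr)\subset B_1$ and
$$g=g(x,r):=M(x,Dr)-M(x,r).$$
Assume that $C_\delta(g+1)r^\kappa\le1$. Then for $|y-x|\le r$ and $\delta r\le s\le t\le2r$,
$$M(y,t)-M(y,s)\le(Cg+C_\delta)\log(2t/s).$$
\end{lemma}
\begin{proof}
Replacing $\delta$ by $\delta/2$ and iterating, we may assume that $t=2s$. Move $y$ to the origin and dilate so that the length $Dr/3$ becomes $1$. The equation now holds in $B_2$. Put $m(\varrho)=\max(1,\sup_{B_\varrho}|u|)$ and $\varrho_0=6/D$. In the new coordinates
$$m(1)\le e^gm(\varrho_0),\qquad 3\delta/D\le s\le\varrho_0/2 .$$

Let $\tilde A$ be the mollification of $A$ at scale $h=(Dr/3)^{\kappa/2}$; if $\alpha=1$, take $\tilde A=A$ and $h=0$. The H\"older constant of $A$ is at most $\Lambda(Dr/3)^\alpha$, so
$$|\nabla\tilde A|\le C,\qquad|A-\tilde A|\le Ch\quad\text{in }B_1,$$
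with $C$ independent of $D$. Take $K$ and $w$ from Theorem \ref{Carleman} and fix $D=100K^2$. Denote by $\|\cdot\|$ the norm in $L^2(w^{-2\tau}dx)$.

Let $\chi$ be a standard cutoff equal to $1$ on $\{s/2\le|x|\le1/2\}$ and supported in $\{s/4\le|x|\le3/4\}$. Put
$$v=\chi u,\qquad E=\big\|(|u|+|\nabla u|)1_{\operatorname{supp}\nabla\chi}\big\|.$$
Testing the equation with $\chi^2w^{-2\tau}u$ gives
\begin{equation}\label{eq:cacc}
\|\nabla v\|\le C_\delta(\tau\|v\|+E).
\end{equation}

A subscript $\varepsilon$ will denote mollification at scale $\varepsilon=\eta/\tau$. If $\eta=\eta(\delta)$ is small, then near the support of $v$ the weight changes by at most a factor $2$ over distances $2\varepsilon$. Decreasing $\eta$ and using \eqref{eq:cacc}, we get
$$\|v-v_\varepsilon\|\le C\varepsilon\|\nabla v\|\le\tfrac12(\|v\|+E).$$
Write
$$\div(\tilde A\nabla v_\varepsilon)=\div\big(\tilde A\nabla v_\varepsilon-(\tilde A\nabla v)_\varepsilon\big)+\div\big((\tilde A-A)\nabla v\big)_\varepsilon+\big(\div(A\nabla v)\big)_\varepsilon .$$
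Since $\tilde A$ is Lipschitz, the first term at a point $x$ is at most $C\varepsilon^{-n}\int_{B(x,\varepsilon)}|\nabla v|$. The second term is at most $Ch/\varepsilon$ times the same quantity. The third has norm at most $C_\delta E/\varepsilon$, because $\div(A\nabla v)=\div(uA\nabla\chi)+A\nabla\chi\cdot\nabla u$. Theorem \ref{Carleman}, applied to $v_\varepsilon$, and \eqref{eq:cacc} yield
$$\tau^{3/2}\|v\|\le C_\delta(1+h\tau)(\tau\|v\|+E)+C_\delta\tau^{3/2}E .$$
Consequently $\|v\|\le C_\delta E$, provided that $\tau$ and $(h^2\tau)^{-1}$ exceed a large constant depending on $\delta$.

By the gradient estimate, $E\le C_\delta[(4K/s)^\tau m(s)+(2K)^\tau m(1)]$. For $s\le\varrho\le1/4$ the maximum principle and the $L^2$--$L^\infty$ estimate give $\sup_{B_\varrho}|u|\le C_\delta(2K\varrho)^\tau\|v\|$. Hence
\begin{equation}\label{eq:three}
m(\varrho)\le C_\delta\big[(8K^2\varrho/s)^\tau m(s)+(4K^2\varrho)^\tau m(1)\big].
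\end{equation}
Take $\tau=g+C'_\delta$ with $C'_\delta$ large; the hypothesis on $g$ allows this. For $\varrho=\varrho_0$ we have $4K^2\varrho_0<1/e$, so the last term is absorbed by the left-hand side. Thus $m(1)\le C_\delta e^gs^{-\tau}m(s)$. Now \eqref{eq:three} with $\varrho=2s$ gives $m(2s)\le C_\delta e^g(16K^2)^\tau m(s)$, as required.
\end{proof}

\section{The set of large values.}\label{sec:large}
\begin{lemma}\label{large}
There are $c,C$ such that if $B(x,Dr)\subset B_1$ and $(g(x,r)+1)r^\kappa\le c$, then
$$\log^+|u|\ge M(x,r)-C(g(x,r)+1)$$
on a subset of $B(x,r)$ of volume at least $cr^n$.
\end{lemma}
\begin{proof}
For a cube $Q$ with center $x_Q$ and diameter $r_Q$ write $M(Q)=M(x_Q,r_Q)$ and $g(Q)=g(x_Q,r_Q)$. We choose a large integer $J$, then a large integer $k$, and finally a small $c$. The children of a cube are its $J^n$ equal closed subcubes. Put $\delta=J^{-k}$ and call $Q$ admissible if $(g(Q)+1)r_Q^\kappa\le c$.

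Let $Q$ be admissible and let $q$ be a descendant of generation at most $k$. Lemma \ref{doubling} gives
\begin{equation}\label{eq:desc}
g(q)\le Cg(Q)+C_\delta,\qquad M(Q)-M(q)\le C_\delta(g(Q)+1),
\end{equation}
where $C$ does not depend on $J$ or $k$. If $c$ is small, Lemma \ref{doubling} therefore applies to all these $q$ as well. Let $g^*(q)$ be the maximum of $g$ over $q$ and its descendants down to generation $k$ of $Q$. Then $g^*(q)\le Cg(q)+C_\delta$.

Let $q$ have side $\ell$ and generation less than $k$. The function $M(x_q,\cdot)$ increases by at most $Cg(q)+C_\delta$ on $[\ell/4,\ell/2]$. Hence it increases by at most $CJ^{-1}g(q)+C_\delta$ on some subinterval $[t,t+(D+1)r_q/J]$. Let $q'$ be a child of $q$ containing a maximum point of $|u|$ on $\overline{B(x_q,t)}$. Then $g(q')$ does not exceed the last increment. We fix $J$ so large that this implies
$$g^*(q')\le\tfrac12g^*(q)+C_\delta .$$
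All other children satisfy $g^*\le g^*(q)$. So in passing to the next generation the average of $g^*$ is multiplied by at most $1-J^{-n}/2$, up to an additive $C_\delta$.

Fix $k$ large. By the last statement and \eqref{eq:desc}, there is a constant $N_1$ such that for every admissible $Q$ with $g(Q)>N_1$ the cubes $q$ of generation $k$ have the following properties:
\begin{itemize}
\item the average of $g(q)$ is at most $g(Q)/2$;
\item $M(Q)-M(q)\le Cg(Q)$;
\item $q$ is admissible.
\end{itemize}
The last property holds because $g(q)+1\le C(g(Q)+1)$ with $C$ independent of $k$, while $r_q^\kappa=J^{-k\kappa}r_Q^\kappa$.

Let $Q_0$ have center $x$ and diameter $r$. Choose $Q_{i+1}$ uniformly at random from generation $k$ of $Q_i$, and stop at the first index $T$ with $g(Q_T)\le N_1$. The index $T$ is bounded, since $\log^+|u|$ is uniformly continuous. We have $\mathbb E\sum_{i<T}g(Q_i)\le2g(Q_0)$. Therefore the terminal cubes $q$ with $M(q)\ge M(Q_0)-Cg(Q_0)$ fill at least half of $Q_0$.

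Let $q$ be a terminal cube with side $\ell$. By Lemma \ref{doubling}, $M(x_q,\ell/4)\ge M(q)-C$. If $M(x_q,\ell/4)>0$, the gradient estimate shows that $\log^+|u|\ge M(q)-C$ on a ball of radius $c\ell$ inside $q$, centered at a maximum point of $|u|$ on $\overline{B(x_q,\ell/4)}$. If $M(x_q,\ell/4)=0$, this inequality holds on all of $q$. Summing over the terminal cubes finishes the proof.
\end{proof}

\section{Growth and total variation.}\label{sec:growth}
The next lemma puts no restriction on the growth of $u$. It is the source of the exponent $\gamma$.

\begin{lemma}\label{growth}
There are $c,C$ with the following property. Let $B(x,2r)\subset B_1$, $m\in\R$ and $L_0:=M(x,r)-m\ge C$. Let $F\ge0$ be locally Lipschitz in $B_1$ and $F\ge\log^+|u|-m$. Then there exist $L\ge L_0$ and $t\in[r,3r/2]$ such that
\begin{equation}\label{eq:margin}
M(x,t+cr/L)\le m+2L
\end{equation}
and
\begin{equation}\label{eq:growth}
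r^{-n}\int_{B(x,t)}(F+r|\nabla F|)\ge c\min\big\{(LL_0)^{1/2},\ (LL_0)^{\gamma/2}r^{-\sigma}\big\}.
\end{equation}
\end{lemma}
\begin{proof}
Put $L(s)=M(x,s)-m$. Let $d_j=c_0r2^{-j\gamma/(2n)}$, $j\ge0$, with $c_0$ chosen so that $\sum d_j=r/2$. Set $t_0=r$ and $t_{j+1}=t_j+d_j$. Since $L(s)$ is bounded, there is a first $j$ with $L(t_{j+1})\le2L(t_j)$. Define $L=L(t_j)$, $d=d_j$ and $t=t_j+d/2$. Then $L\ge2^jL_0$, so
\begin{equation}\label{eq:d}
(d/r)^n\ge c(L_0/L)^{\gamma/2}.
\end{equation}
In particular $d\ge cr/L$, and \eqref{eq:margin} follows.

Let $\eta$ be a small constant and
$$R=\eta\min\{d,(d/L)^\theta\}.$$
Consider the radii $a_i=t_j+iDR$ for $0\le i\le[d/(4DR)]$. The total increment of $L(s)$ over these radii is at most $L$. So at least $cd/R$ indices satisfy $L(a_{i+1})-L(a_i)\le CLR/d$. For each of them choose a maximum point $y_i\in\partial B(x,a_i)$ of $|u|$ on $\overline{B(x,a_i)}$. Then
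$$g(y_i,R)\le CLR/d\le C\eta L,$$
and for $\alpha<1$ we have $(g(y_i,R)+1)R^\kappa\le C\eta^\kappa$. If $\eta$ is small and $L_0$ is large, Lemma \ref{large} shows that $F\ge L/2$ on a fixed proportion of $B(y_i,R)$. Thus the average of $F$ over $B(y_i,R)$ is at least $c_1L$.

Choose $k$ with $d/8<2^kR\le d/4$. The balls $B(y_i,2^kR)$ lie in $B(x,t)$. If the average of $F$ over one of them exceeds $c_1L/2$, then
\begin{equation}\label{eq:alt1}
\int_{B(x,t)}F\ge cLd^n.
\end{equation}
Otherwise the Poincar\'e inequality, applied on successive dyadic scales, gives for every selected $i$
$$L\le C\sum_{l=0}^k(2^lR)^{1-n}\int_{B(y_i,2^lR)}|\nabla F| .$$
The numbers $|y_i-x|$ are $R$-separated, so any point lies in at most $C2^l$ of the balls $B(y_i,2^lR)$. We sum over $i$. Since $\sum_l2^{l(2-n)}<\infty$, we obtain
\begin{equation}\label{eq:alt2}
\int_{B(x,t)}|\nabla F|\ge cLdR^{n-2}\ge c\min\{Ld^{n-1},\ L^\gamma d^{2-\gamma}\}.
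\end{equation}
In view of \eqref{eq:d}, each of \eqref{eq:alt1} and \eqref{eq:alt2} implies \eqref{eq:growth}.
\end{proof}

\section{Number of balls with bounded doubling index.}\label{sec:packing}
We begin with a standard fact about the case of bounded growth.

\begin{lemma}\label{regular}
For every $H>0$ there is $c_H\in(0,1)$ with the following property. Let $r\le c_H$ and $B(x,2r)\subset B_1$. Suppose that $u$ has a zero in $B(x,r)$ and
$$0<\sup_{B(x,2r)}|u|\le e^H\sup_{B(x,r)}|u|.$$
Then there is a ball $b=B(z,c_Hr)\subset B(x,2r)$ such that $u(z)=0$, $\nabla u(z)\ne0$ and $|\nabla u-\nabla u(z)|\le|\nabla u(z)|/10$ in $b$. In particular, $H^{n-1}(Z_u\cap\frac12b)\ge c(c_Hr)^{n-1}$.
\end{lemma}
\begin{proof}
Suppose that there are counterexamples with $c_H\to0$. After rescaling and normalization, a subsequence converges in $C^1_{\rm loc}(B_2)$ to a solution $v\not\equiv0$ of an equation with constant coefficients, and $v$ has a zero in $\overline{B_1}$. Take a point within distance $1/4$ of this zero at which $v\ne0$, and let $z$ be the zero of $v$ nearest to that point. By Hopf's lemma $\nabla v(z)\ne0$. The $C^1$ convergence now gives a contradiction. The last assertion follows by projecting $Z_u$ along $\nabla u(z)$.
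\end{proof}

Call $B(y,s)$ \emph{bad} if $B(y,4s)\subset B_1$ and $M(y,2s)-M(y,s)>N_0$. The constant $N_0\ge\log3$ is chosen so large that, by the Harnack inequality, $u$ has a zero in $B(y,4s)$ whenever $B(y,s)$ is bad. Let $r_0$ be a small constant to be fixed below. For $x\in B_1$ define
$$\rho(x)=\min\Big\{r_0(1-|x|),\ \inf_{B(y,s)\text{ bad}}(|x-y|+s)\Big\},\qquad f(x)=M(x,\rho(x)/4).$$
The function $\rho$ is $1$-Lipschitz. The radii of bad balls are bounded from below, because $\log^+|u|$ is uniformly continuous. Hence $\rho>0$ and $(1-|x|)/\rho(x)$ is bounded, by a constant that depends on $u$.

The balls $B(x,\rho(x)/4)$ and $B(x,\rho(x)/2)$ are not bad, so $M(x,\rho(x))\le f(x)+2N_0$. The gradient estimate gives $|\nabla u|\le Ce^{f(x)}/\rho(x)$ in $B(x,\rho(x)/2)$. It follows that $f$ is locally Lipschitz and
\begin{equation}\label{eq:f}
f\ge\log^+|u|,\qquad|\nabla f|\le C/\rho,\qquad f\le M(x,\rho(x))\ \text{ in }B(x,\rho(x)/2).
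\end{equation}
The constant here does not depend on $r_0$.

\begin{prop}\label{packing}
If $r_0$ is a sufficiently small constant, then
$$\int_{B_1}\frac{1-|x|}{\rho(x)}\,dx\le C\big(1+H^{n-1}(Z_u\cap B_1)\big).$$
\end{prop}
\begin{proof}
Choose a maximal family of disjoint balls $B(x_i,\rho_i/10)$, where $\rho_i=\rho(x_i)$. Since $\rho$ is $1$-Lipschitz, the balls $B(x_i,\rho_i/2)$ cover $B_1$. So the integral is comparable to the finite sum
$$S=\sum_i(1-|x_i|)\rho_i^{n-1}.$$
By disjointness, for any $y$ and $s$,
\begin{equation}\label{eq:net}
\#\{i:\ s\le\rho_i\le2s,\ |x_i-y|\le24\rho_i\}\le C.
\end{equation}

Put $m_i=M(x_i,\rho_i)$ and $H_i=M(x_i,16\rho_i)-m_i$. We will choose a large constant $H$ and then $r_0\le c_H/8$. Divide the indices into three classes:
\begin{itemize}
\item[(I)] $\rho_i=r_0(1-|x_i|)$;
\item[(II)] $\rho_i<r_0(1-|x_i|)$ and $H_i\le H$;
\item[(III)] $\rho_i<r_0(1-|x_i|)$ and $H_i>H$.
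\end{itemize}
The first class contributes at most $r_0^{-1}\sum\rho_i^n\le C/r_0$ to $S$.

Let $i$ belong to the second class. There is a bad ball $B(y,s)$ with $|x_i-y|+s<2\rho_i$. Hence $u$ has a zero in $B(x_i,8\rho_i)$ and $M(x_i,8\rho_i)>0$. Lemma \ref{regular} applies with $r=8\rho_i$ and gives a ball $b_i$. If $B(y,2s)\subset b_i$, then $\sup_{B(y,2s)}|u|\le3\sup_{B(y,s)}|u|$, because $\nabla u$ is almost constant in $b_i$. So such a ball $B(y,s)$ is not bad. It follows that
$$c_H\rho_i/2\le\rho\le17\rho_i\quad\text{in }\tfrac12b_i.$$
By \eqref{eq:net} the balls $\frac12b_i$ have bounded overlap. The second class thus contributes at most $C(H)\,H^{n-1}(Z_u\cap B_1)$.

It remains to show that the third class contributes at most $S/2$. The constants below do not depend on $H$ or $r_0$. For $i$ in this class apply Lemma \ref{growth} with
$$x=x_i,\qquad r=16\rho_i,\qquad m=m_i,\qquad F=(f-m_i)_+ .$$
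We obtain $L_i>H$ and $t_i\le24\rho_i$. By \eqref{eq:f}, $F$ vanishes in $B(x_i,\rho_i/2)$, so by the Poincar\'e inequality the first term in \eqref{eq:growth} is dominated by the second. Therefore
\begin{equation}\label{eq:charge}
\rho_i^{n-1}\le C(L_i^{-1/2}+\rho_i^\sigma)\int_{E_i}\frac{dy}{\rho(y)},\qquad E_i=B(x_i,t_i)\cap\{f>m_i\}.
\end{equation}
The restriction $f>m_i$ is what controls the overlap of the sets $E_i$.

\begin{claim}\label{count}
Let $H$ be large and $r_0$ small. For every $y\in B_1$ and every integer $j\ge1$, at most $Cj$ indices of the third class satisfy $y\in E_i$ and $L_i\le2^j$.
\end{claim}
\begin{proof}[Proof of the claim]
Put $h(s)=M(y,s)-f(y)$. Let $\rho_*$ be the largest radius $\rho_i$ among the indices in question. Applying \eqref{eq:margin} to the corresponding index, and using $m_i<f(y)$, we get
$$h(c2^{-j}\rho_*)\le2^{j+1}.$$
Discard the indices with $\rho_i>c'2^{-j\max(1,1/\kappa)}\rho_*$, where $c'$ is small. By \eqref{eq:net} there are at most $Cj$ of them.

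Take a remaining index and put $r=40\rho_i$. Since $\rho(y)\le25\rho_i$, we have
\begin{equation}\label{eq:h}
0\le h(r)\le h(Dr)\le2^{j+1}.
\end{equation}
Thus $g=g(y,r)=h(Dr)-h(r)$ is at most $2^{j+1}$, and $(g+1)r^\kappa$ is small. Lemma \ref{doubling} with $\delta=1/40$ gives
$$M(y,r)-m_i\le M(x_i,2r)-M(x_i,\rho_i)\le C(g+1).$$
The left-hand side is at least $h(r)$, because $m_i<f(y)$. It is also at least $H$, because $B(x_i,16\rho_i)\subset B(y,r)$. For large $H$ this implies
$$h(Dr)+1\ge(1+c)(h(r)+1).$$
The function $h$ is non-decreasing. By \eqref{eq:h}, the last inequality can hold for at most $Cj$ remaining radii $r$ whose mutual ratios are at least $D$. Together with \eqref{eq:net} this proves the claim.
\end{proof}

By the claim and \eqref{eq:net}, for every $y$,
$$\sum_{i:\,y\in E_i}(L_i^{-1/2}+\rho_i^\sigma)\le C\sum_{j:\,2^j>H}j2^{-j/2}+Cr_0^\sigma .$$
The right-hand side is as small as we wish if $H$ is large and $r_0$ is small. Also $1-|x_i|\le2(1-|y|)$ for $y\in E_i$. Multiplying \eqref{eq:charge} by $1-|x_i|$ and summing, we see that the third class contributes at most $S/2$. Since $S$ is finite, the proposition follows.
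\end{proof}

\section{Lower bound for the nodal volume.}
\begin{proof}[Proof of Theorem \ref{Nad}]
Replacing $u(x)$ by $u(tx)$ and letting $t\uparrow1$ at the end, we may assume that the equation holds near $\overline{B_1}$. Normalize $u$ by $\sup_{B_{1/4}}|u|=1$. Then $N(u)=M(0,1/2)$ and $f=0$ in $B_{1/8}$. The Poincar\'e inequality, \eqref{eq:f} and Proposition \ref{packing} give
$$\int_{B_{3/4}}(f+|\nabla f|)\le C\int_{B_{3/4}}\frac{dx}{\rho(x)}\le C\big(1+H^{n-1}(Z_u\cap B_1)\big).$$
If $N(u)$ is large, Lemma \ref{growth} with $x=0$, $r=1/2$, $m=0$ and $F=f$ shows that the left-hand side is at least $cN(u)^\gamma$. This proves \eqref{eq:main}.

Now let $u(0)=0$. For $r<1/4$ the function $u(4rx)$ solves an equation of the same class. By \eqref{eq:main} there is a constant $H$, independent of $r$, such that
$$H^{n-1}(Z_u\cap B_{4r})\ge r^{n-1}\qquad\text{or}\qquad0<\sup_{B_{2r}}|u|\le e^H\sup_{B_r}|u|.$$
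Take $r=\min(c_H,1/8)$ and use Lemma \ref{regular} in the second case. In both cases $H^{n-1}(Z_u\cap B_1)\ge c$. Together with \eqref{eq:main} this gives the second assertion.
\end{proof}

\section{Eigenfunctions and Yau's conjecture.}
\begin{proof}[Proof of Theorem \ref{Yau}]
The equation reads $\div(A\nabla u)+\lambda\omega u=0$, where $\omega=\sqrt{\det g}$ and $A=\omega g^{-1}$. Suppose that $u$ has no zeros in a ball of radius $r$. Testing with $\chi^2/u$, where $\chi$ is a cutoff in that ball, gives
$$\lambda\int\omega\chi^2\le\int A\nabla\chi\cdot\nabla\chi,$$
so $r\le C/\sqrt\lambda$. Hence for large $\lambda$ there are $c\lambda^{n/2}$ disjoint balls $B(x_i,2r)\subset B_1$ with $u(x_i)=0$ and $r=c_1/\sqrt\lambda$, where $c_1$ is a small constant.

Let $\phi$ solve the same equation in $B(x_i,2r)$ with boundary values $1$. If $c_1$ is small, then $1/2\le\phi\le2$, and $|\nabla\phi|\le C/r$ in $B(x_i,r)$. We have $\div(\phi^2A\nabla(u/\phi))=0$. After rescaling $B(x_i,r)$ to $B_1$, the matrix $\phi^2A$ satisfies \eqref{eq:A} with a fixed $\Lambda$. By Theorem \ref{Nad} each ball contains nodal volume at least $cr^{n-1}$. The sum over $i$ is at least $c\sqrt\lambda$.

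If $g$ is Lipschitz, then $h(x,t)=u(x)e^{\sqrt\lambda t}$ solves \eqref{eq:pde} in dimension $n+1$ with the Lipschitz matrix $\operatorname{diag}(A,\omega)$. We have $Z_h=Z_u\times\R$ and $N(u)\le N(h)+\sqrt\lambda/4$. Now \eqref{eq:main} with $\gamma=1$ and the first part of the theorem give $N(u)\le CH^{n-1}(Z_u\cap B_1)$.
\end{proof}

\section{A thin tube with a small nodal set.}
In this section we prove Theorem \ref{Ex}. We construct a solution $v$ that is supported in a thin tube and grows like $e^{\mu z}$ along its axis. Then we subtract a constant, so that the nodal set stays inside the tube. Let $0<\alpha<1$ and let $\mu$ be large. Constants depend only on $n$ and $\alpha$.

\subsection*{The layers}
Put $K_0=\mu$ and
$$\ell_j=(K_j^{-1}\log^2K_j)^{\frac1{1+\alpha}},\qquad d_j=\ell_j^\alpha K_j,\qquad K_{j+1}=K_j+d_j,\qquad p_j=K_j-\mu .$$
Then $d_j\ell_j=\log^2K_j$ and $K_j\to\infty$. Since $1-\ell_{j+1}/\ell_j$ is comparable to $\ell_j^\alpha$, we have $\ell_j\le C(\ell_j^{1-\alpha}-\ell_{j+1}^{1-\alpha})$. Set $s_0=0$, $s_{j+1}=s_j+10\ell_j$ and $s_\infty=\lim s_j$. For a suitable constant $C_0\ge1$ the number
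$$R=C_0\ell_0^{1-\alpha}=C_0(\mu^{-1}\log^2\mu)^{\frac{1-\alpha}{1+\alpha}}$$
satisfies $s_\infty\le R/2$. We will use the inequalities
\begin{equation}\label{eq:scales}
K_j^{-1}\le\ell_j,\qquad\ell_j/R\le\ell_j^\alpha .
\end{equation}

Write $x=(x',z)\in\R^{n-1}\times\R$, $r=|x'|$ and $s=|r-R|$. Let $\vartheta\in[0,\pi]$ be the angle between $x'$ and the first axis. We work in the shell $s<s_\infty$. Its halves $r\ge R$ and $r\le R$ are treated separately by the same formulas, which agree near $r=R$. Put $I_j(a,b)=[s_j+a\ell_j,s_j+b\ell_j]$ and call $\{s\in I_j(0,10)\}$ the $j$-th layer.

Let $w(s)=R^{n-2}$ on $I_0(0,10)$. For $j\ge1$ let $w$ be constant on $I_j(1,10)$, equal to the value of $r^{n-2}$ at $s=s_j$. Interpolate smoothly on $I_j(0,1)$, so that in the $j$-th layer
$$|w/r^{n-2}-1|\le C\ell_j/R,\qquad|w'/w|+\ell_j|w''/w|\le C/R .$$
Let $\Pi$ be the orthogonal projection onto the tangent space of the sphere on which $r$ and $z$ are constant. For a function $a(s)$ to be chosen, put $A_0=wr^{2-n}(I+(a-1)\Pi)$. Then
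$$\div(A_0\nabla v)=wr^{2-n}\big[w^{-1}\partial_s(w\partial_sv)+ar^{-2}\Delta_{S^{n-2}}v+\partial_z^2v\big].$$

\subsection*{The modes}
Let $m_j$ be the integer part of $r\sqrt{\mu^2+p_j^2}$, with $r$ taken at $s=s_j$. Let $Y_j(\vartheta)$ be the zonal spherical harmonic of degree $m_j$ with $Y_j(0)=1$. Its eigenvalue is $\lambda_j=m_j(m_j+n-3)$. The function $\mathcal E=Y_j^2+Y_j'^2/\lambda_j$ satisfies
$$\mathcal E'=-2(n-3)\cot\vartheta\;Y_j'^2/\lambda_j .$$
So on $(0,\pi/2]$ it is non-increasing, while $\mathcal E\sin^{2(n-3)}\vartheta$ is non-decreasing. In particular $|Y_j'|\le\sqrt{\lambda_j}$, and $Y_j\ge1/2$ for $\vartheta\le1/(2\sqrt{\lambda_j})$. By symmetry about $\pi/2$ we conclude that
\begin{equation}\label{eq:Y}
c\lambda_j^{3-n}\le\mathcal E\le1\quad\text{on }[0,\pi].
\end{equation}

Put $k_j=p_j+2d_j$ and
$$Q_j=e^{\mu z-\phi_j(s)}Y_j(\vartheta),\qquad P_j=e^{\mu z-\psi_j(s)}\cos(k_jz+\mu s).$$
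We call the exponential factors the amplitudes of these modes. Here $\psi_j$ is linear with slope $k_j$. The function $\phi_j$ is smooth and convex, with
$$\phi_j'=p_j\ \text{ for }s\le s_j+\ell_j/4,\qquad\phi_j'=p_j+3d_j\ \text{ for }s\ge s_j+\ell_j,$$
and $|\phi_j''|+\ell_j|\phi_j'''|\le Cd_j/\ell_j$. The additive constants are fixed by
$$\phi_0(0)=0,\qquad\psi_j=\phi_j\ \text{ at }s_j+3\ell_j,\qquad\phi_{j+1}=\psi_j\ \text{ at }s_j+8\ell_j .$$

The mode $P_j$ is harmonic in $(s,z)$ and does not depend on $\vartheta$. Therefore it solves $\div(A_0\nabla P_j)=0$ on $I_j(1,10)$, whatever $a$ is. On $I_{j-1}(6,10)\cup I_j(0,5)$, where the first interval is omitted for $j=0$, define
$$a=\frac{r^2}{\lambda_j}\Big(\mu^2+\phi_j'^2-\phi_j''-\frac{w'}w\phi_j'\Big).$$
Then $Q_j$ solves the equation there. On the gaps $I_j(5,6)$ interpolate $a$ linearly. By \eqref{eq:scales} and the choice of $m_j$, we have $|a-1|\le C\ell_j^\alpha$ and $|a'|\le C\ell_j^{\alpha-1}$ in the $j$-th layer. Hence in that layer
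\begin{equation}\label{eq:A0}
|A_0-I|\le C\ell_j^\alpha,\qquad|\nabla A_0|\le C\ell_j^{\alpha-1}.
\end{equation}

\subsection*{Gluing}
Take cutoffs $\chi_j(s)$ and $\tilde\chi_j(s)$ of class $C^4$, whose transitions are affine rescalings of one fixed monotone polynomial. The cutoff $\chi_j$ rises from $0$ to $1$ on $I_{j-1}(6,7)$ and falls to $0$ on $I_j(4,5)$; for $j=0$ it equals $1$ on $I_0(0,4)$. The cutoff $\tilde\chi_j$ rises on $I_j(1,2)$ and falls on $I_j(9,10)$. Put
$$v=\sum_j(\chi_jQ_j+\tilde\chi_jP_j)\ \text{ for }s<s_\infty,\qquad v=0\ \text{ for }s\ge s_\infty .$$

In the shell, $\div(A_0\nabla v)$ vanishes outside the zones $I_j(1,2)$, $I_j(4,5)$, $I_j(6,7)$ and $I_j(9,10)$. In each zone two modes are present and only one of them is being cut off. Let $\mathcal A$ be the amplitude of the other one. The slopes of the two exponents differ by $d_j$, and the zone is at distance $\ell_j$ from the point where the amplitudes coincide. So the amplitude of the mode being cut off is at most $e^{-\log^2K_j}\mathcal A$.

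Each differentiation costs at most a power of $K_j$. We have $|\nabla P_j|\ge\mu e^{\mu z-\psi_j}$, and \eqref{eq:Y} bounds $|\nabla Q_j|$ from below. Thus in each zone
$$K_j^{-C}\mathcal A\le|\nabla v|,\qquad|\nabla v|+|\nabla^2v|\le K_j^C\mathcal A .$$
Moreover $\div(A_0\nabla v)=\Re(e^{\zeta z}h(s,\vartheta))$ there, with $\zeta=\mu$ or $\zeta=\mu+ik_j$. Define the vector field $G=\Re(\zeta^{-1}e^{\zeta z}h)\,e_z$. Then
$$\div G=\div(A_0\nabla v),\qquad|G|+|\nabla G|\le K_j^Ce^{-\log^2K_j}\mathcal A,$$
and $G$ vanishes on the boundary of the zone. With $\xi=\nabla v$, put
$$E=\frac{G\otimes\xi+\xi\otimes G}{|\xi|^2}-\frac{(G\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}$$
in the zones, and $E=0$ elsewhere. This matrix is symmetric and continuous, $E\nabla v=G$, and $|E|+|\nabla E|\le K_j^{-1}$.

Let $A=A_0-E$ in the shell and $A=I$ outside it. Then $\div(A\nabla v)=0$ in the shell, and $A$ satisfies \eqref{eq:A0}. This implies \eqref{eq:A} with $\Lambda=\Lambda(n,\alpha)$. Indeed, given two points, we use the gradient bound if their distance is less than the larger of their two scales $\ell_j$, and the bound for $|A-I|$ otherwise.

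In the $j$-th layer
\begin{equation}\label{eq:decay}
|v|\le2e^{\mu z-\Phi_j},\qquad\Phi_j:=\phi_j(s_j)\ge10\sum_{i<j}p_i\ell_i,
\end{equation}
and $|\nabla v|$ obeys the same bound with an extra factor $K_j^C$. For large $i$ we have $p_i\ell_i\ge\log^2K_i$. So $v$ and $\nabla v$ tend to zero as $s\to s_\infty$, and $v$ is a weak solution in all of $\R^n$.

\subsection*{The level set}
In the shell $v$ is a $C^4$ function of three variables, so by Sard's theorem it has a regular value $t\in[1,2]$. We claim that for every $z_0$
\begin{equation}\label{eq:area}
H^{n-1}(\{v=t,\ z_0\le z\le z_0+1\})\le C\mu R^{n-2}(1+|z_0|).
\end{equation}

We use a classical consequence of Rolle's theorem. Consider a real linear differential equation of order $q$ with constant coefficients, whose characteristic roots have imaginary parts at most $k$ in absolute value. On an interval of length less than $\pi/k$ the operator is a product of real first order operators. Hence a nonzero solution has at most $q-1$ zeros on such an interval.

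Let us count the isolated zeros of $v-t$ on coordinate segments in the $j$-th layer.
\begin{itemize}
\item As a function of $\vartheta$, it is a polynomial in $\cos\vartheta$ of degree at most $CK_jR$.
\item As a function of $z$, it is a combination of exponentials with exponents $0$, $\mu$, $\mu\pm ik_j$. It has at most $CK_j$ zeros on $[z_0,z_0+1]$.
\item As a function of $s$, it is monotone on $I_j(0,1)$. On each $I_j(l,l+1)$, $1\le l\le9$, it solves an equation of the above type with bounded order and $k=\mu$. It has at most $CK_j\ell_j$ zeros.
\end{itemize}
By the area formula, the area of a surface is at most the sum of its three coordinate projections, counted with multiplicity. So in the coordinates $(s,R\vartheta,z)$ this part of the level set has area at most $CK_j\ell_jR$. In $\R^n$ its measure is at most $CK_j\ell_jR^{n-2}$.

By \eqref{eq:decay}, only the layers with $\Phi_j\le\mu(z_0+1)+\log2$ meet the set in \eqref{eq:area}. If $J$ is the last of them, then
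$$\sum_{j\le J}K_j\ell_j\le\mu\ell_0+2\sum_{j<J}(\mu+p_j)\ell_j\le C\mu R+\Phi_J .$$
This proves \eqref{eq:area}.

\begin{proof}[Proof of Theorem \ref{Ex}(a)]
On the line $r=R$, $\vartheta=0$ we have $v=e^{\mu z}$, and $|v|\le2e^{\mu z}$ everywhere. Let $u=v-t$, and move the origin to the zero of $u$ on this line. Then $N(u)=\mu/4+O(1)$. By \eqref{eq:area},
$$H^{n-1}(Z_u\cap B_1)\le C\mu R^{n-2}\le C\mu^\gamma(\log\mu)^{2(1-\gamma)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ex}(b)]
We make the tube narrower as the solution grows. Take $n=3$ and $\alpha=1/2$, and fix $\mu$ so large that the right-hand side of the first bound in \eqref{eq:A0} is much smaller than $\varepsilon$. Put
$$b(z)=(1+z^2/T^2)^{-1/2}$$
with $T$ large. We first repeat the construction for the equation $\div(bA\nabla v)=0$.

The function $q=(\sqrt b)''/\sqrt b$ satisfies $\int_\R|q|\le C/T$. For $\Re\zeta=\mu$ solve by iteration the equation
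$$y(z)=1+\int_{-\infty}^z\frac{1-e^{-2\zeta(z-z')}}{2\zeta}\,q(z')y(z')\,dz',$$
and put $X_\zeta=b^{-1/2}e^{\zeta z}y$. Let $\mathcal D=b^{-1}\partial_zb\,\partial_z$. Then $\mathcal DX_\zeta=\zeta^2X_\zeta$, and uniformly in $z$ and $\zeta$,
$$X_\zeta=b^{-1/2}e^{\zeta z}(1+O(1/T)),\qquad X_\zeta'/X_\zeta=\zeta+O(1/T).$$

Replace the modes by
$$Q_j=X_\mu e^{-\phi_j}Y_j,\qquad P_j=e^{-\psi_j}\Re(X_{\mu+ik_j}e^{i\mu s}).$$
They solve the equation with matrix $bA_0$ on the same intervals as before. They obey the same estimates, with all amplitudes multiplied by $b^{-1/2}$. The error in a zone is now $b\Re(X_\zeta h)=\div(bG)$, where $G=\Re(\zeta^{-2}X_\zeta'h)\,e_z$. The same formula for $E$ gives a continuous symmetric matrix $A$ with $|A-I|\le\varepsilon/2$ and $\div(bA\nabla v)=0$.

In the proof of \eqref{eq:area} only the count in the variable $z$ changes. The operators $\mathcal D$ and $\mathcal D-\mu^2$ have the positive solutions $1$ and $X_\mu$, so each is a product of two real first order operators. Their product maps $v-t$ to $\Re(\beta X_{\mu+ik_j})$, where $\beta$ does not depend on $z$. The argument of $X_{\mu+ik_j}$ has derivative $k_j+O(1/T)$. By Rolle's theorem $v-t$ still has at most $CK_j$ isolated zeros on a unit interval. Since $\log b^{-1/2}\le|z|$, the estimate \eqref{eq:area} remains true.

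For $\eta>0$ consider the diffeomorphism of $\R^3$
$$\Psi(x',z)=\eta\Big(b(z)x',\int_0^zb\Big).$$
For $|x'|\le1$ we have $D\Psi=\eta b\,(I+O(1/T))$. The function $u=v\circ\Psi^{-1}-t$ solves $\div(\hat A\nabla u)=0$, where
$$\hat A\circ\Psi=\eta b\,\frac{D\Psi\,A\,D\Psi^{\top}}{\det D\Psi}=A+O(1/T)\qquad\text{for }|x'|\le1 .$$
Outside the image of the shell $u$ is locally constant, so there we may interpolate $\hat A$ continuously to $I$. Fix $T$ so large that $|\hat A-I|\le\varepsilon$ everywhere.

Finally, $b(z)(1+|z|)\le2T$. For small $\eta$, the estimate \eqref{eq:area} gives
$$H^2(Z_u\cap B_2)\le C(\mu)\,\eta^2\int_{\{z:\ \eta|\int_0^zb|\le3\}}b^2(z)(1+|z|)\,dz\le C(\mu)\,T\eta .$$
The set $\{v=t\}$ is non-empty and does not depend on $\eta$. So for small $\eta$ the function $u$ has a zero in $B_1$. Move the origin to this zero and take $\eta$ so small that $C(\mu)T\eta\le\varepsilon$.
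\end{proof}

\end{document}
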